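\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{remark}[theo]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\St{\mathrm{St}}
\def\prim{\mathrm{prim}}

\begin{document}

\title{Equivariant valuations on cones and the symbol groups of birational geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ranks of the symbol groups of equivariant birational geometry, for every finite abelian group and in every dimension. As conjectured by Kontsevich, Pestun and Tschinkel, the primitive part comes from cusp forms in dimensions two and three, and vanishes rationally in higher dimensions. We also compute the order of the symbol $[0,0,1]$, confirming their conjectured value at prime levels and refuting it at infinitely many composite levels. Finally, we find the sharp range in which the integral groups vanish.
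\end{abstract}

\section{Introduction}

For a finite abelian group $A$, let $X_n(A)$ be the set of $n$-tuples that generate $A$. The {\it symbol group} $\cB_n(A)$ is the abelian group generated by symbols $[a_1,\ldots,a_n]$, $(a_1,\ldots,a_n)\in X_n(A)$, that are symmetric in their entries and satisfy
\begin{equation}
\label{relB}
[a,b,\ldots]=
\begin{cases}
[a,b-a,\ldots]+[a-b,b,\ldots]&\text{if }a\neq b,\\
[a,0,\ldots]&\text{if }a=b.
\end{cases}
\end{equation}
The group $\cM_n(A)$ is defined in the same way by symmetric symbols with
\begin{equation}
\label{relM}
\langle a,b,\ldots\rangle=\langle a,b-a,\ldots\rangle+\langle a-b,b,\ldots\rangle\quad\text{for all }a,b.
\end{equation}
Its quotient by the relations $\langle -a,\ldots\rangle=-\langle a,\ldots\rangle$ is denoted by $\cM_n^-(A)$, with symbols $\langle\ldots\rangle^-$. A subscript $\Q$ or $\C$ indicates extension of scalars.

These groups were introduced by Kontsevich, Pestun, Tschinkel \cite{KPT}; for the short form \eqref{relB} of the relations, see Hassett, Kresch, Tschinkel \cite{HKT}. Suppose that an abelian group with character group $A$ acts faithfully on a smooth complex projective $n$-fold. Each component of the fixed locus gives a symbol, formed by its tangent weights, and the sum of these symbols in $\cB_n(A)$ is an equivariant birational invariant. This construction led to the Burnside groups of Kresch, Tschinkel \cite{KT22}. For later developments, see Kresch, Tschinkel \cite{KT26} and Cavenaghi, Katzarkov, Kontsevich \cite{CKK}. The first two groups differ only by torsion.

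\begin{theo}[Kresch, Tschinkel \cite{KT21}]
\label{comparison}
If $A\neq0$, then $\cB_n(A)_\Q\cong\cM_n(A)_\Q$.
\end{theo}

For $n=n'+n''$ with $n',n''\geq1$, Kontsevich, Pestun, Tschinkel \cite[Section 5]{KPT} define a comultiplication
\begin{align*}
\Delta_{n',n''}:\cM_n(A)_\Q&\to\bigoplus_{A''\subset A}\cM_{n'}(A/A'')_\Q\otimes\cM^-_{n''}(A'')_\Q,\\
\langle a_1,\ldots,a_n\rangle&\mapsto\sum_{|I|=n'}\langle a_i \bmod A'':i\in I\rangle\otimes\langle a_j:j\notin I\rangle^-,
\end{align*}
where in each term $A''$ is the subgroup generated by the $a_j$, $j\notin I$. It induces a map $\Delta^-_{n',n''}$ in which every $\cM$ is replaced by $\cM^-$. The {\it primitive parts} $\cM_{n,\prim}(A)_\Q$ and $\cM^-_{n,\prim}(A)_\Q$ are the common kernels of the maps $\Delta_{n',n''}$ and of the maps $\Delta^-_{n',n''}$, respectively. Computer experiments led to the following predictions in \cite[Sections 3 and 5]{KPT}.

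\begin{conj}[Kontsevich, Pestun, Tschinkel]
\label{conjKPT}
Let $A=\Z/N$, $N\geq2$.
\begin{description}
\item{(i)} The two primitive parts agree for $n\geq2$. They come from cusp forms on $\GL(n)$ if $n=2,3$, and they vanish if $n\geq4$.
\item{(ii)} The element $[0,0,1]\in\cB_3(A)$ has order $(N^2-1)/24$ if $N\geq7$ is a prime, and it is zero otherwise.
\end{description}
\end{conj}

The ranks for $n=2$ were determined by Zhang \cite{Zha}. Kresch, Tschinkel \cite{KT21} showed that the element in (ii) is torsion, and obtained the upper bound for its order at prime levels. Our aim is to settle both parts of Conjecture~\ref{conjKPT}.

We start from the classification of equivariant valuations on lattice polygons by B\"or\"oczky, Domokos, Freyer, Haberl, Li \cite{BDFHL}, which builds on \cite{BDFHHL} and on Freyer, Ludwig, Rubey \cite{FLR}. There, the value of a valuation at the standard triangle is split into half a sum over the edges and a remainder. The remainder is encoded by a power series $\varrho$ with dihedral symmetry that satisfies a three-term equation, and the homogeneous solutions are counted by modular forms. In terms of $f(x,y)=\varrho(x,y-x)/(xy)$, the conditions on $\varrho$ read
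$$
f(x,y)=f(y,x)=-f(-x,y),\qquad f(x,y)=f(x,y-x)+f(x-y,y).
$$
These are the relations of $\cM_2^-$. Moreover, a homomorphism on $\cM_n(A)$ is a simple $\GL(n,\Z)$ equivariant valuation on rational cones, valued at functions on $X_n(A)$ (cf.\ \cite[Section 4]{KPT}). We show that the splitting persists for these valuations in every dimension. Summation over facets also produces the invariant that detects $[0,0,1]$. To count the solutions of the three-term equation, we replace the decomposition under dilations used in \cite{BDFHL} by the decomposition under all Hecke operators.

Let $\A=\R\times\A_f$ be the adeles of $\Q$, and let $K_n=\GL(n,\widehat\Z)$. For a smooth representation $V$ of $\GL(n,\A_f)$, we consider the coinvariants
$$
V(A)=\big(V\otimes\C[X_n(A)]\big)_{K_n}.
$$
If $X_n(A)\neq\emptyset$, then $K_n$ acts transitively on it, and $V(A)$ is isomorphic to the space of vectors fixed by the stabilizer of a tuple. For $n=2,3$, let $C_n$ be the sum of the finite parts of the cuspidal automorphic representations of $\GL(n,\A)$ that have the infinitesimal character of the trivial representation and, if $n=3$, an odd central character. We set $c_n(A)=\dim C_n(A)$. For example, $c_2(\Z/N)$ is the dimension of the space of weight two cusp forms for $\Gamma_1(N)$.

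\begin{theo}
\label{primitive}
For any finite abelian group $A\neq0$, we have
$$
\cM_{n,\prim}(A)_\C\cong\cM^-_{n,\prim}(A)_\C\cong
\begin{cases}
C_n(A)&\text{if }n=2,3,\\
0&\text{if }n\geq4.
\end{cases}
$$
\end{theo}

To state the ranks, let $\varphi$ be Euler's function. If $A=\Z/d_1\oplus\cdots\oplus\Z/d_r$ with $r\geq1$ and $1<d_1\mid\cdots\mid d_r$, then we set
\begin{align*}
\mathsf P_A(z)&=c_2(A)z^2+c_3(A)z^3-\lfloor\varphi(d_1)/2\rfloor(-z)^r,\\
\mathsf Q_A(z)&=\sum_{k\geq1}\ \sum_{0=A_0\subsetneq\cdots\subsetneq A_k=A}\ \prod_{i=1}^k\mathsf P_{A_i/A_{i-1}}(z).
\end{align*}
For the trivial group, we set $\mathsf Q_0=1$.

\begin{theo}
\label{ranks}
If $A\neq0$, then $\sum_{n\geq1}\dim\cM_n^-(A)_\Q\,z^n=\mathsf Q_A(z)$, and
$$
\sum_{n\geq1}\dim\cB_n(A)_\Q\,z^n=\mathsf Q_A(z)+z\sum_{\substack{A''\subset A\\ A/A''\text{ cyclic}}}\left\lceil\frac{\varphi(|A/A''|)}2\right\rceil\mathsf Q_{A''}(z).
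$$
\end{theo}

In particular, for a prime $p\geq5$, the ranks of $\cB_n(\Z/p)$ for $n=2,3,4$ are
$$
\frac{p^2+23}{24},\qquad\frac{(p-5)(p-7)}{24}+c_3(\Z/p),\qquad c_3(\Z/p),
$$
and $\cB_n(\Z/p)$ is finite for all $n\geq5$.

The next two theorems concern the integral groups. Their proofs are elementary. We set $h(2)=h(3)=1$, and $h(d)=\frac{d^2}{24}\prod_{p\mid d}(1-p^{-2})$ for $d>1$ coprime to $6$, so that $h(p)=(p^2-1)/24$ for a prime $p\geq5$.

\begin{theo}
\label{order}
For $N\geq2$, the order of $[0,0,1]\in\cB_3(\Z/N)$ is the greatest common divisor of the numbers $h(p)$, where $p$ runs over the prime divisors of $N$.
\end{theo}

Thus Conjecture~\ref{conjKPT} (ii) holds for all primes, and fails for $N=p^k$ whenever $p\geq7$ and $k\geq2$. The smallest counterexample is $N=49$, while the experiments in \cite{KPT} covered $N\leq23$.

\begin{theo}
\label{vanishing}
Let $A\neq0$ and $n\geq2$.
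\begin{description}
\item{(i)} If $|A|<2^n$, then $\cB_n(A)=0$, with exactly two exceptions: $\cB_2(\Z/3)$ and $\cB_3(\Z/7)$. If $|A|=2^n$, then $\cB_n(A)\neq0$.
\item{(ii)} If $|A|<3^{n-1}$, then $\cB_n(A)_\Q=0$.
\end{description}
\end{theo}

\begin{remark}
The bound in (ii) is sharp as well, because $\cB_n(\Z/3^{n-1})_\Q\neq0$ by Theorem~\ref{ranks}. Logarithmic vanishing ranges with bases $2$ and $3$ were suggested by the computations in \cite{KPT}, and conjectured by Tschinkel, Yang, Zhang \cite{TYZ} in the setting of combinatorial Burnside groups. We do not determine the full torsion subgroup of $\cB_n(A)$, nor a closed formula for $c_3(A)$.
\end{remark}

Section~\ref{secPrelim} collects identities between symbols and relates $\cM_n^-$ to group cohomology. The splitting is established in Section~\ref{secSplit}, and Theorems~\ref{primitive} and \ref{ranks} follow in Section~\ref{secHecke}. Theorems~\ref{order} and \ref{vanishing} are proved in Sections~\ref{secOrder} and \ref{secVanish}.

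\section{Preliminaries}
\label{secPrelim}

Let $B$ be the quotient of the polynomial ring $\Z[x_a:a\in A]$ by the quadratic relations \eqref{relB}, where $[a,b]$ is read as $x_ax_b$. The relations preserve the subgroup generated by the indices. Hence the degree $n$ part of $B$ is $\bigoplus_{A'\subset A}\cB_n(A')$. The rings $M$ and $M^-$ are obtained in the same way from the other two families of groups.

In $B$, we write $t=s_0=x_0$, and $s_a=x_a+x_{-a}$ for $a\neq0$. In $M$, we write $s_a=x_a+x_{-a}$ for all $a$, and $t=s_0=2x_0$. In terms of cones, $x_a$ stands for a ray and $s_a$ for a line. There is a ring homomorphism $B\to M$ preserving $t$ and the $x_a$, $a\neq0$, so the following lemma also holds in $M_\Q$. For identities of this kind, see \cite{KPT,KT21,KT22}.

\begin{lemma}
\label{identities}
The following statements hold in $B$.
\begin{description}
\item{(i)} $x_b^2=tx_b$ and $x_bx_{-b}=0$ for $b\neq0$.
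\item{(ii)} $x_{a_1+\cdots+a_k}$ divides $x_{a_1}\cdots x_{a_k}$ for $k\geq1$.
\item{(iii)} $s_ax_b=s_{a+b}x_b$ and $s_as_b=s_{a+b}s_b$ for all $a,b$.
\end{description}
\end{lemma}
\begin{proof}
Part (i) is \eqref{relB} for the pairs $(b,b)$ and $(b,0)$. If $b\neq0$, then the pair $(a,a+b)$ gives $x_ax_b=x_{a+b}(x_a-x_{-b})$, and (ii) follows by induction.

In (iii), we may assume that $b\neq0$. If $a=0$ or $a=-b$, then the first identity follows from (i). Otherwise it is the difference of the relations
$$
x_{a+b}x_b=x_{a+b}x_{-a}+x_ax_b,\qquad x_{-a}x_b=x_{-a}x_{a+b}+x_{-a-b}x_b.
$$
The second identity follows by applying the first to $(a,b)$ and to $(a+b,-b)$.
\end{proof}

Let $\Gamma=\GL(n,\Z)$, let $\nu=\binom n2$, and let $\St_n=\St(\Q^n)$ be the Steinberg module. According to Bykovskii \cite{Byk} (see also Church, Putman \cite{CP}), $\St_n$ has the following presentation. The generators are the apartment classes $\{v_1,\ldots,v_n\}$ of the bases of $\Z^n$. They are alternating, they do not depend on the signs of the $v_i$, and
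$$
\{v_1,v_2,\ldots\}=\{v_1+v_2,v_2,\ldots\}+\{v_1,v_1+v_2,\ldots\}.
$$
Twisting by the determinant makes the generators symmetric and odd in each entry. We view $X_n(A)$ as a subset of $\Z^n\otimes A$, and express its elements in the basis $v_1,\ldots,v_n$. As in \cite{KPT}, this yields
\begin{equation}
\label{steinberg}
\cM_n^-(A)_\C=\big(\St_n\otimes\det\otimes\C[X_n(A)]\big)_\Gamma.
\end{equation}

Let $\overline X$ be the Borel--Serre bordification of the symmetric space of $\SL(n,\R)$, and let $\overline X_W$ be the closed face belonging to a subspace $W\subset\Q^n$ of dimension $n'$. These spaces are contractible, and their stabilizers in $\Gamma$ act on them properly and cocompactly. Their compactly supported cohomology is concentrated in degree $\nu$. There it equals $\St_n$ and $\St(W)\otimes\St(\Q^n/W)$, respectively, twisted by the orientation character $({\rm sgn}\det)^{n-1}$ (Borel, Serre \cite{BS}; cf.\ Putman, Studenmund \cite{PS}). Let $P$ be the stabilizer of $\Q^{n'}$. It follows that for any $\C\Gamma$-module $L$, the cohomology of $\Gamma$ vanishes above degree $\nu$, and
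\begin{align}
\label{duality}
H^\nu(\Gamma;{\det}^n\otimes L)&=(\St_n\otimes\det\otimes L)_\Gamma,\\
\label{dualityP}
H^\nu(\Gamma\cap P;{\det}^n\otimes L)&=(\St_{n'}\otimes\St_{n''}\otimes\det\otimes L)_{\Gamma\cap P}.
\end{align}
The unipotent radical of $\Gamma\cap P$ adds combinations of the last $n''$ entries of a tuple to the first $n'$ entries. Its set of orbits on $X_n(A)$ is therefore
\begin{equation}
\label{orbits}
\bigsqcup_{A''\subset A}X_{n'}(A/A'')\times X_{n''}(A'').
\end{equation}
Thus for $L=\C[X_n(A)]$, the space \eqref{dualityP} is the complexified target of $\Delta^-_{n',n''}$.

\begin{lemma}
\label{restriction}
Either the restriction map from \eqref{duality} to \eqref{dualityP} vanishes for every $L$, or it is a non-zero multiple of $\Delta^-_{n',n''}$ whenever $L=\C[X_n(A)]$.
\end{lemma}
\begin{proof}
The restriction map is induced by the map $H_c^\nu(\overline X)\to\bigoplus_WH_c^\nu(\overline X_W)$, that is, by a $\GL(n,\Q)$ equivariant map
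$$
\partial:\St_n\to\bigoplus_W\St(W)\otimes\St(\Q^n/W).
$$
The element $\partial\{v_1,\ldots,v_n\}$ is fixed by the torus that is diagonal in the basis $v_1,\ldots,v_n$. It has finite support, so it is supported on coordinate subspaces.

By the Solomon--Tits theorem, a Steinberg module has a basis indexed by the unipotent upper triangular matrices. The torus permutes this basis by conjugation, and only the identity has a finite orbit. Hence the component at a coordinate subspace is a multiple of $\{v_i:i\in I\}\otimes\{v_j:j\notin I\}$. By equivariance, the coefficient is the sign of the corresponding shuffle times a constant $\lambda$ that depends only on $n'$ and $n''$. The twist by $\det$ removes the signs. If $\lambda=0$, then $\partial=0$. Otherwise we obtain $\lambda\Delta^-_{n',n''}$.
\end{proof}

\section{Splitting of equivariant valuations}
\label{secSplit}

First we show that the valuations in question vanish on cones containing a plane. The averaging argument is that of Kresch, Tschinkel \cite{KT21}.

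\begin{lemma}
\label{planes}
We have $s_as_b=0$ in $M_\Q$ for all $a,b\in A$.
\end{lemma}
\begin{proof}
Let $O$ be the $\SL(2,\Z)$ orbit of $(a,b)$, and let $\Sigma=\sum_{(u,v)\in O}x_ux_v$. Summing \eqref{relM} over $O$ gives $\Sigma=2\Sigma$. The product
$$
s_us_v=x_ux_v+x_vx_{-u}+x_{-u}x_{-v}+x_{-v}x_u
$$
is constant on $O$ by Lemma~\ref{identities} (iii), and $(u,v)\mapsto(v,-u)$ preserves $O$. Therefore $|O|\,s_as_b=4\Sigma=0$.
\end{proof}

Let $y_a=\frac12(x_a-x_{-a})$, so that $x_a=y_a+\frac12s_a$. Lemma~\ref{planes} gives
\begin{equation}
\label{halfsum}
x_{a_1}\cdots x_{a_n}=y_{a_1}\cdots y_{a_n}+\frac12\sum_{i=1}^ns_{a_i}\prod_{j\neq i}y_{a_j},
\end{equation}
which is the counterpart of the splitting in \cite[Theorem 2]{BDFHL}. We write $\cM_1^+(A')$ for the subspace of $\cM_1(A')_\Q$ spanned by the $s_a$, where $a$ generates $A'$. Its dimension is $\lceil\varphi(|A'|)/2\rceil$ if $A'$ is cyclic, and zero otherwise.

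\begin{prop}
\label{splitting}
For $n\geq2$, we have
$$
\cM_n(A)_\Q\cong\cM_n^-(A)_\Q\oplus\bigoplus_{A''\subset A}\cM_1^+(A/A'')\otimes\cM^-_{n-1}(A'')_\Q,
$$
and the quotient map induces an isomorphism $\cM_{n,\prim}(A)_\Q\cong\cM^-_{n,\prim}(A)_\Q$.
\end{prop}
\begin{proof}
The ring involution $\iota(x_a)=-x_{-a}$ of $M_\Q$ fixes $y_a$ and negates $s_a$. Hence \eqref{halfsum} is the decomposition into eigenvectors of $\iota$. The invariant part of \eqref{relM} says that the $y_a$ satisfy \eqref{relM}, and clearly $y_{-a}=-y_a$. Thus $x_a\mapsto y_a$ defines a section $\theta:M^-_\Q\to M_\Q$ of the quotient map. By \eqref{halfsum}, its image is the $(+1)$-eigenspace.

On the second summand of the proposition, we define $\Psi(s_{a\bmod A''}\otimes w)=s_a\theta(w)$. If $w=\langle b_2,\ldots,b_n\rangle^-$, then the value is $s_ax_{b_2}\cdots x_{b_n}$ by Lemma~\ref{planes}. It does not depend on the lift $a$, by Lemma~\ref{identities} (iii). The image of $\Psi$ is the $(-1)$-eigenspace in $\cM_n(A)_\Q$, again by \eqref{halfsum}. In $\Delta_{1,n-1}(s_ax_{b_2}\cdots x_{b_n})$, the terms with $a$ or $-a$ in the second factor cancel in pairs. Therefore $\Delta_{1,n-1}\Psi$ is the identity, which proves the decomposition.

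Since $\Delta_{n',n''}\iota=(\iota\otimes1)\Delta_{n',n''}$, the primitive part is stable under $\iota$. It meets the $(-1)$-eigenspace trivially, because $\Delta_{1,n-1}$ is injective there. On the $(+1)$-eigenspaces, the quotient maps identify $\Delta_{n',n''}$ with $\Delta^-_{n',n''}$.
\end{proof}

\section{Hecke components}
\label{secHecke}

By \eqref{steinberg}, \eqref{duality} and Proposition~\ref{splitting}, it remains to understand restriction maps in top degree cohomology. For earlier work on cohomology in and near this degree, see Lee, Szczarba \cite{LSz}, Lee, Schwermer \cite{LSch}, Miller, Patzt, Putman \cite{MPP}, Scalamandre \cite{Sca} and Deng \cite{Den}. We use Franke's description of automorphic forms, and begin by recalling what we need.

A {\it module of rank $m$} is a $(\mathfrak{gl}_m,{\rm O}(m))\times\GL(m,\A_f)$-module. Its {\it weights} are the $m$ numbers forming its generalized infinitesimal character, and its {\it centre} is their mean. All our modules have distinct real weights that are congruent modulo $\Z$. We write $\times$ for normalized parabolic induction, $|\cdot|$ for the adelic absolute value of the determinant, and $\widetilde\tau=\tau\otimes\C[\log|\cdot|]$. Cuspidal and discrete automorphic representations may be twisted by real powers of $|\cdot|$.

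For a module $Y$ of rank $m$, let $E$ be the irreducible finite dimensional representation of $\mathfrak{gl}_m$ whose dual has the weights of $Y$. We set
$$
e(Y)=\binom m2-\max\{q:H^q(\mathfrak{gl}_m,\SO(m);Y\otimes E)\neq0\},
$$
with $e(Y)=\infty$ if there is no cohomology. If the weights are {\it consecutive}, that is, they form a progression of difference one, and the centre is $c$, then we also consider the representation
$$
T(Y)=H^{\binom m2}\big(\mathfrak{gl}_m,{\rm O}(m);Y\otimes|{\det}|_\infty^{-c}({\rm sgn}\det)^m\big)
$$
of $\GL(m,\A_f)$.

A {\it support} is a finite set $\Pi$ of cuspidal representations whose weights, taken together, are distinct and consecutive. Its rank is the sum of the ranks of its members. Let $\cA_\Pi$ be the space of automorphic forms with cuspidal support $\Pi$, including their products with powers of $\log|\cdot|$. For each ordering $\sigma=(\pi_1,\ldots,\pi_r)$ of $\Pi$, the corresponding cuspidal component of the constant term is a homomorphism
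$$
c_\sigma:\cA_\Pi\to\widetilde\pi_1\times\cdots\times\widetilde\pi_r.
$$
A {\it link} is a pair $(\pi,\pi|\cdot|)$ of members of $\Pi$. Let $D(\sigma)$ be the set of links for which $\pi$ precedes $\pi|\cdot|$ in $\sigma$. Any set $J$ of links partitions $\Pi$ into {\it segments} $\{\pi,\pi|\cdot|,\ldots,\pi|\cdot|^{k-1}\}$. If $\pi$ has rank $d$, then we call $(d,k)$ the {\it type} of the segment.

\begin{description}
\item{(F1)} (Franke \cite[Theorem 18]{Fra98}, Franke, Schwermer \cite{FS}.) We have
$$
T_n:=H^\nu(\Gamma;{\det}^n\otimes C^\infty(K_n))=\bigoplus_\Pi T(\cA_\Pi),
$$
where $\Pi$ runs over the supports of rank $n$ and centre $0$. The analogous statement holds in each degree and for both signs, so $e(\cA_\Pi)\geq0$ for every support. The cohomology of $\Gamma\cap P$ is computed in the same way by automorphic forms induced from the Levi factor, and restriction corresponds to the constant term along $P$ (cf.\ Schwermer \cite[\S1]{Sch}).

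\item{(F2)} (M{\oe}glin, Waldspurger \cite{MW}.) Each segment is the cuspidal support of a unique discrete representation $\tau$, spanned by iterated residues of Eisenstein series at simple poles. Every discrete representation arises in this way. The map $c_\sigma$ is injective on $\tau$ for the increasing ordering of the segment, and zero for the other orderings.

\item{(F3)} (Franke \cite[Theorem 14]{Fra98}.) For a set $J$ of links, list the discrete representations $\tau_1,\ldots,\tau_k$ of its segments by non-increasing centres, breaking ties arbitrarily. Let $Y_J=\widetilde\tau_1\times\cdots\times\widetilde\tau_k$. The main values of the derivatives of Eisenstein series define linear maps ${\rm Eis}_J:Y_J\to\cA_\Pi$, whose images together span $\cA_\Pi$.

Let $\sigma_J$ be the concatenation of the increasing orderings of the segments, so that $D(\sigma_J)=J$. By (F2) and the constant term formula (see Bernstein, Lapid \cite[\S6]{BL}), the cuspidal constant terms of these series are sums over the shuffles of the segments, and the trivial shuffle contributes the inducing section. Hence $c_\sigma{\rm Eis}_J=0$ unless $J\subset D(\sigma)$, and $c_{\sigma_J}{\rm Eis}_J$ is the embedding of $Y_J$ given by (F2).

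\item{(F4)} (Shapiro's lemma and Kostant's theorem; see Borel, Wallach \cite[III.3]{BW}.) An {\it inversion} of $Y_1\times\cdots\times Y_k$ is a pair of weights $u$ of $Y_i$ and $v$ of $Y_j$ with $i<j$ and $u<v$. We have
$$
e(Y_1\times\cdots\times Y_k)\geq e(Y_1)+\cdots+e(Y_k)+\#\{\text{inversions}\}.
$$
If $Y_1\times Y_2$ has consecutive weights and no inversions, and $e(Y_1),e(Y_2)\geq0$, then $T(Y_1\times Y_2)=T(Y_1)\times T(Y_2)$.

\item{(F5)} (Clozel \cite[Lemme 4.9]{Clo}, Speh \cite{Spe}, Vogan, Zuckerman \cite{VZ}.) Let $\tau$ have type $(d,k)$, and let $\varepsilon\in\{0,1\}$ be the parity of $d$. Up to a twist, $\tau_\infty$ is cohomologically induced from a character of $\GL(k,\C)^{\lfloor d/2\rfloor}\times\GL(k,\R)^\varepsilon$. The highest degree of its $(\mathfrak{sl}_{dk},\SO(dk))$-cohomology is $\frac14(dk(dk+1)+dk^2+\varepsilon k)-1$. Thus
$$
e(\widetilde\tau)=\tfrac14\big(d(d-1)k^2-(3d+\varepsilon)k+4\big).
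$$
This equals $1-k$ if $d=1$. It is zero for the types $(2,1)$, $(3,1)$ and $(2,2)$, and it is positive for all other types with $d\geq2$.
\end{description}

For a cuspidal $\pi$ with consecutive weights, we have $T(\widetilde\pi)=\pi_f$ in rank two. In ranks one and three, the same holds if the central character is odd, and $T(\widetilde\pi)=0$ otherwise. This accounts for the definition of $C_2$ and $C_3$. We also note that $(C^\infty(K_n)\otimes L)_{K_n}=L$ for $L=\C[X_n(A)]$, and hence
\begin{equation}
\label{TnA}
T_n(A)=\cM_n^-(A)_\C.
\end{equation}

A {\it cut} of a support is a partition $\Pi=\Pi_1\sqcup\Pi_2$ into non-empty sets such that all weights of $\Pi_1$ exceed all weights of $\Pi_2$. A link can cross a cut only if it consists of two characters whose weights are adjacent to the cut. In particular, at most one link crosses a given cut.

\begin{lemma}
\label{filtration}
The module $\cA_\Pi$ has a finite filtration whose quotients are the $Y_J$. For any cut, the constant term induces a surjection $c:\cA_\Pi\to\cA_{\Pi_1}\times\cA_{\Pi_2}$. If no link crosses the cut, then $c$ is an isomorphism. If a link $l$ crosses it, then $\ker c$ has a filtration whose quotients are the $Y_J$ with $l\in J$.
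\end{lemma}
\begin{proof}
Enumerate the sets of links as $J^1,J^2,\ldots$, with subsets preceding their supersets. By (F3), the matrix of maps $c_{\sigma_{J^i}}{\rm Eis}_{J^j}$ is triangular with injective diagonal entries. Therefore the submodule
$$
F^i=\bigcap_{j<i}\ker c_{\sigma_{J^j}}
$$
is the direct sum of the images of the ${\rm Eis}_{J^j}$, $j\geq i$. Moreover, $c_{\sigma_{J^i}}$ identifies $F^i/F^{i+1}$ with $Y_{J^i}$.

Given a cut, choose such enumerations for $\Pi_1$ and $\Pi_2$, and order the pairs $(J_1,J_2)$ lexicographically. As induction is exact, the successive kernels of the maps $c_{\sigma_{J_1}}\times c_{\sigma_{J_2}}$ filter $\cA_{\Pi_1}\times\cA_{\Pi_2}$ with quotients $Y_{J_1}\times Y_{J_2}$.

For $\Pi$, list the sets $J=J_1\cup J_2$ first, in the same order, and then those containing the crossing link, if there is one. For $J=J_1\cup J_2$, we may take $Y_J=Y_{J_1}\times Y_{J_2}$, and then $c_{\sigma_J}=(c_{\sigma_{J_1}}\times c_{\sigma_{J_2}})\circ c$. Hence $c$ respects the filtrations, is an isomorphism on the quotients indexed by these $J$, and vanishes on the remaining submodule.
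\end{proof}

\begin{lemma}
\label{uncut}
If $\Pi$ has no cut and $T(\cA_\Pi)\neq0$, then $\Pi$ consists of a single cuspidal representation of rank at most three.
\end{lemma}
\begin{proof}
We may assume that $\Pi$ has rank at least two. The weight of each character in $\Pi$ lies strictly between two weights of some $\pi\in\Pi$, since otherwise there would be a cut next to it. Fix $J$. The weights of a segment of $k$ characters are consecutive, so they all lie between the same two weights of such a $\pi$. In either order, this segment forms at least $k$ inversions with the segment containing $\pi$. By (F5), its total contribution to the bound (F4) for $e(Y_J)$ is at least $k+(1-k)=1$. All other contributions are non-negative.

By Lemma~\ref{filtration}, we have $e(Y_J)\leq0$ for some $J$. Then $\Pi$ contains no character, and $Y_J$ has no inversions. Since there is no cut, $J$ has a single segment, and its type is $(2,1)$, $(3,1)$ or $(2,2)$.

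It remains to exclude the type $(2,2)$, which is an instance of a phenomenon studied by Rohlfs, Speh \cite{RS}. After a twist, $\Pi=\{\pi|\cdot|^{-1/2},\pi|\cdot|^{1/2}\}$, where $\pi$ has weights $\pm1$. Thus $\pi_\infty$ is the discrete series whose $\SO(2)$-types have absolute value at least $3$. Let $\tau$ be the discrete representation with support $\Pi$. Write $\cA_\Pi=\cA^0\otimes\C[\log|\cdot|]$, where $\cA^0$ consists of the forms invariant under positive real scalars. Since $T(Y_\emptyset)=0$, it suffices to show that every $(\mathfrak{sl}_4,\SO(4))$-cochain of degree $6$ with values in $\tau$ is exact in $\cA^0$.

Every $\SO(4)$-type of $\cA^0$ occurs in $\pi_\infty\times\pi_\infty$. It therefore contains a character $(i,j)$ of $\SO(2)^2$ with $|i|+|j|\geq6$. The characters in the $9$-dimensional space $\mathfrak p=\mathfrak{sl}_4/\mathfrak{so}_4$ satisfy $|i|+|j|\leq2$, so those in $\Lambda^7\mathfrak p\cong\Lambda^2\mathfrak p$ satisfy $|i|+|j|\leq4$. Hence there are no non-zero $7$-cochains, and every $6$-cochain is closed.

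The Casimir operator $\Omega$ acts on the Eisenstein series induced from $\pi|\cdot|^s\otimes\pi|\cdot|^{-s}$ by a non-zero multiple of $4s^2-1$. Comparing constant coefficients in the Laurent expansion at $s=1/2$ shows that the residues lie in $\Omega\cA^0$; that is, $\tau\subset\Omega\cA^0$. Since $\SO(4)$ acts semisimply, any $6$-cochain with values in $\tau$ equals $\Omega\omega$ for a $6$-cochain $\omega$ with values in $\cA^0$. Now $\omega$ is closed, and $\Omega$ acts by zero on cohomology with trivial coefficients (cf.\ \cite[I.4]{BW}). Thus $\Omega\omega$ is exact.
\end{proof}

A {\it run} is a support of the form $R=\{\chi|\cdot|^u,\ldots,\chi|\cdot|^{u+m-1}\}$, where $\chi$ is a character of finite order. For a set $J$ of its links, let $N_J$ be the finite part of $\tau_1\times\cdots\times\tau_k$. Here each $\tau_i$ is a twist of $\chi\circ\det$.

We recall the structure of these representations from Zelevinsky \cite[\S2]{Zel}. At each prime $p$, the component $N_{\emptyset,p}$ is multiplicity free, and its irreducible subquotients $\Theta_p(I)$ are indexed by the sets $I$ of links. The representation $\Theta_p(I)$ occurs in $N_{J,p}$ if and only if $J\subset I$, and it is one-dimensional if $I$ contains all links. If $R$ is cut at the link $l$, then the subquotients of $\Theta_p(I_1)\times\Theta_p(I_2)$ are $\Theta_p(I_1\cup I_2)$ and $\Theta_p(I_1\cup I_2\cup\{l\})$. For an irreducible subquotient $\Theta=\bigotimes_p\Theta_p(I_p)$ of $N_\emptyset$, we set $J(\Theta)=\bigcap_pI_p$. Then $\Theta$ occurs in $N_J$ if and only if $J\subset J(\Theta)$.

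The summand of the cohomology belonging to a run was studied by Franke \cite{Fra08}. In top degree there is a short direct argument.

\begin{lemma}
\label{runs}
If $\chi$ is even, then $T(\cA_R)=0$. If $\chi$ is odd, then $T(\cA_R)$ has the same irreducible subquotients, with multiplicities, as $\sum_J(-1)^{|J|}N_J$. In both cases, $T(c)$ is injective for every cut of $R$.
\end{lemma}
\begin{proof}
Filtering $Y_J$ by the degree in the logarithms shows that every irreducible subquotient of its cohomology occurs in $N_J$. We claim that the multiplicity of $\Theta$ in $T(\cA_R)$ is one if $\chi$ is odd and $J(\Theta)=\emptyset$, and zero otherwise. This holds for $m=1$, and we use induction on $m$.

Suppose that some link $l$ is not in $J(\Theta)$, and cut $R$ at $l$. By Lemma~\ref{filtration}, $\Theta$ does not occur in the cohomology of $\ker c$. By (F4), it therefore has the same multiplicity in $T(\cA_R)$ as in $T(\cA_{R_1})\times T(\cA_{R_2})$. There is exactly one pair of irreducible subquotients $(\Theta_1,\Theta_2)$ for the two shorter runs such that $\Theta$ occurs in $\Theta_1\times\Theta_2$. It occurs there once, and $J(\Theta)=J(\Theta_1)\cup J(\Theta_2)$. The claim follows in this case.

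If $J(\Theta)$ contains all links, then $\Theta$ is a character of the determinant. If it occurred, then $T_m$ would contain a non-zero vector fixed by $\SL(m,\widehat\Z)$. By \eqref{duality}, the space of such vectors is a quotient of a sum of copies of $(\St_m\otimes\C)_{\SL(m,\Z)}$. The latter vanishes for $m\geq2$ by Lee, Szczarba \cite{LSz}. This proves the claim.

The alternating sum has the same multiplicities, since $\sum_{J\subset J(\Theta)}(-1)^{|J|}$ vanishes unless $J(\Theta)=\emptyset$. Finally, an irreducible subquotient $\Theta$ of $\ker T(c)$ would have the crossing link in $J(\Theta)$, which the claim excludes.
\end{proof}

We now divide an arbitrary support at all cuts that are not crossed by a link, and call the pieces $\Pi_1,\ldots,\Pi_k$ its {\it blocks}. In a support of rank at least two without a cut, the extreme weights do not belong to characters. Hence each block is a run or has no cut, and adjacent runs have different characters $\chi$. Conversely, any sequence of blocks with these properties gives a unique support of centre $0$, after each block is twisted by the appropriate power of $|\cdot|$. Lemma~\ref{filtration} and (F4) yield
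\begin{equation}
\label{blocks}
T(\cA_\Pi)\cong T(\cA_{\Pi_1})\times\cdots\times T(\cA_{\Pi_k}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{primitive}]
We compute the common kernel on $T_n$ of the restrictions to the maximal parabolic subgroups. By (F1), this can be done for each support separately. If $\Pi$ has a cut, then $T(c)$ is injective for some cut. This follows from Lemma~\ref{filtration} if $\Pi$ has at least two blocks, and from Lemma~\ref{runs} otherwise. If $\Pi$ has no cut, then Lemma~\ref{uncut} applies. As cusp forms have no constant terms, the common kernel is $C_n$ for $n=2,3$, and zero for $n\geq4$.

None of these restriction maps is zero, as we see by taking a support built from $n$ distinct odd characters. Thus the second alternative in Lemma~\ref{restriction} holds. The functor $V\mapsto V(A)$ is exact, so \eqref{TnA} gives the statement for $\cM^-_{n,\prim}(A)_\C$. Proposition~\ref{splitting} completes the proof.
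\end{proof}

\begin{proof}[Proof of Theorem~\ref{ranks}]
We insert Lemmas~\ref{uncut} and \ref{runs} into \eqref{blocks}, and sum over $\Pi$. It follows that $T_n$ has the same multiplicities as the signed sum of all products $V_1\times\cdots\times V_k$ of total rank $n$ in which each factor is the appropriate twist of one of the following:
\begin{itemize}
\item $C_2$ or $C_3$, with sign $+1$;
\item $\chi\circ\det$ on $\GL(m,\A_f)$, with $\chi$ odd and $m\geq1$, with sign $(-1)^{m-1}$.
\end{itemize}
Each such sequence appears once, because the runs are recovered by grouping consecutive factors with the same $\chi$. The twists are trivial on the groups $K_m$. The Iwasawa decomposition, Frobenius reciprocity and \eqref{orbits} give
\begin{equation}
\label{hall}
(V'\times V'')(A)\cong\bigoplus_{A''\subset A}V'(A/A'')\otimes V''(A'').
\end{equation}

Let $A'$ have invariant factors $1<d_1\mid\cdots\mid d_r$. If $m<r$, then $X_m(A')$ is empty. Otherwise the stabilizer of the standard generating tuple, padded with zeros, consists of the $g\in K_m$ with $g_{ij}\equiv\delta_{ij}\pmod{d_j}$ for $j\leq r$. Its determinants fill $\widehat\Z^\times$ if $m>r$, and they are the units congruent to $1$ modulo $d_1$ if $m=r$. For odd $\chi$, the space $(\chi\circ\det)(A')$ is therefore one-dimensional if $m=r$ and the conductor of $\chi$ divides $d_1$, and zero otherwise. There are $\lfloor\varphi(d_1)/2\rfloor$ such characters.

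Hence the signed count of single factors at $A'\neq0$, graded by rank, is $\mathsf P_{A'}(z)$. At the trivial group it is zero, since $C_m(0)\subset\cM_m^-(0)_\C=0$. Now \eqref{TnA} and \eqref{hall} give the first formula. The second follows from Theorem~\ref{comparison} and Proposition~\ref{splitting}, the coefficient of $z$ being immediate.
\end{proof}

\section{Torsion in dimension three}
\label{secOrder}

We first parametrize certain homomorphisms on $\cB_2$, and then extend them to $\cB_3$ by summing over facets. We regard a homomorphism as a function of the entries of a symbol.

\begin{lemma}
\label{flow}
Let $d>1$ be coprime to $6$, and let $\gamma\in\Q/\Z$. There exists a homomorphism $f:\cB_2(\Z/d)\to\Q/\Z$ satisfying
\begin{equation}
\label{halfplane}
f(a,0)=\gamma,\qquad f(a,b)+f(-a,b)=\gamma\quad(a,b\neq0)
\end{equation}
on generating pairs if and only if $2h(d)\gamma=0$.
\end{lemma}
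\begin{proof}
Choose $\kappa$ with $2\kappa=\gamma$, and put $\eta(a,b)=\kappa-f(a,b)$ for $a,b\neq0$. Symmetry and \eqref{halfplane} say that $\eta$ is symmetric and odd in each variable. The relations \eqref{relB} for the pairs $(a,a)$ and $(a,0)$ then both say that $\eta(a,a)=-\kappa$. With $(u,v,w)=(a,-b,b-a)$, the remaining relations become
\begin{equation}
\label{triangle}
\eta(u,v)+\eta(v,w)+\eta(w,u)=\kappa\qquad(u+v+w=0,\ u,v,w\neq0).
\end{equation}
For the triple $(u,u,-2u)$, this reads $2\eta(u,-2u)=2\kappa$.

We form a graph whose vertices are the unordered generating triples occurring in \eqref{triangle}, up to a common sign. Its half-edges are the unordered generating pairs $\{u,v\}$ with $u,v\neq0$ and $u\neq\pm v$, up to a common sign. The half-edge $\{u,v\}$ is attached to $\{u,v,-u-v\}$, and it forms an edge together with $\{u,-v\}$. The vertices $\{u,u,-2u\}$ are leaves, and all other vertices have degree three.

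The graph is connected. Indeed, the maps sending $(u,v)$ to $(v,u)$, $(u,-u-v)$ and $(u,-v)$ generate $\GL(2,\Z)$, which acts transitively on generating pairs. A sequence of these moves can enter or leave an omitted triple $\{u,-u,0\}$ only through the vertex $\{u,u,-2u\}$.

There are $24h(d)$ ordered generating triples with sum zero. Among them, $3\varphi(d)$ contain a zero, and another $3\varphi(d)$ contain a repetition. The number of vertices is thus
$$
\frac{24h(d)-6\varphi(d)}{12}+\frac{\varphi(d)}2=2h(d).
$$
Our conditions say precisely that $\eta$ is a flow with outflow $\kappa$ at each vertex of degree three, and outflow $\kappa$ or $\kappa+\frac12$ at each leaf. On a connected graph, prescribed outflows can be realized if and only if their sum is zero. Since there is at least one leaf, $\eta$ exists if and only if $2h(d)\kappa\in\{0,\frac12\}$, that is, $2h(d)\gamma=0$.
\end{proof}

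\begin{proof}[Proof of Theorem~\ref{order}]
Let $g$ be the greatest common divisor in the statement.

For the upper bound, let $p$ be a prime. The element $\delta=ts_a\in\cB_2(\Z/p)$ does not depend on $a\neq0$, by Lemma~\ref{identities} (iii). We check that $h(p)\delta=0$ (cf.\ \cite{KT21}). If $p=2$, then $tx_1=x_1x_{-1}=0$. If $p=3$, then $0=x_1x_2=x_1^2+x_2^2=\delta$.

If $p\geq5$, then take any homomorphism $f:\cB_2(\Z/p)\to\Q/\Z$, and choose $\gamma$ with $2\gamma=f(\delta)$. The function $f(a,0)-\gamma$ is odd, so it equals $2\psi(a)$ for an odd function $\psi$ on the non-zero residues. The formulas
$$
f'(a,0)=2\psi(a),\qquad f'(a,b)=\psi(a)+\psi(b)\quad(a,b\neq0)
$$
respect \eqref{relB}. Since $s_ax_b=tx_b$ for $b\neq0$, the homomorphism $f-f'$ satisfies \eqref{halfplane}. Lemma~\ref{flow} gives $h(p)f(\delta)=0$. As $f$ was arbitrary, $h(p)\delta=0$.

If $a\in\Z/N$ has order $p$, then $[0,0,1]=t^2x_1=ts_ax_1$ by Lemma~\ref{identities} (iii). Thus $[0,0,1]$ is annihilated by $h(p)$ for each $p\mid N$, and hence by $g$.

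For the lower bound, we may assume that $N$ is coprime to $6$. Let $\gamma=1/(2g)$. As $g$ divides $h(d)$ for every divisor $d>1$ of $N$, Lemma~\ref{flow} applies to each non-zero subgroup of $\Z/N$. We obtain a symmetric function $f$ on all pairs other than $(0,0)$ that satisfies \eqref{relB} and \eqref{halfplane}. We define a symmetric function on generating triples by
\begin{align*}
F(a,b,c)&=f(a,b)+f(a,c)+f(b,c)-\gamma\qquad(a,b,c\neq0),\\
F(a,b,0)&=2f(a,b).
\end{align*}
Let us verify \eqref{relB} in the first two entries. If $c=0$, then it holds because it holds for $f$. If $a=b=0$, then it is trivial. For $a,c\neq0$, we have
$$
F(a,a,c)=\gamma+2f(a,c)-\gamma=F(a,0,c),\qquad F(a,-a,c)=0+\gamma-\gamma=0.
$$
These are the relations for the pairs $(a,a)$ and $(a,0)$. Finally, if $a$, $b$, $a-b$ and $c$ are non-zero, then $f(b-a,c)+f(a-b,c)=\gamma$ gives
$$
F(a,b-a,c)+F(a-b,b,c)=f(a,b)+f(a,c)+f(b,c)+\gamma-2\gamma=F(a,b,c).
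$$
Hence $F$ is a homomorphism on $\cB_3(\Z/N)$, and $F(0,0,1)=2\gamma$ has order $g$.
\end{proof}

\section{Vanishing ranges}
\label{secVanish}

In this section we work in the ring $B$. By Lemma~\ref{identities} (i), any $w\in B$ satisfies
\begin{equation}
\label{absorb}
tw=x_bw\quad\text{if $x_b$ divides $w$.}
\end{equation}
The case $l=0$ of the next lemma is due to Kresch, Tschinkel \cite{KT22}.

\begin{lemma}
\label{zerosum}
Let $w=x_{a_1}\cdots x_{a_k}$ with all $a_i\neq0$. If $\sum e_ia_i=0$ for a non-zero vector $e\in\{0,\ldots,2^l\}^k$, then $t^lw=0$.
\end{lemma}
\begin{proof}
We use induction on $l$, and prove at the same time that $x_{\sum e_ia_i}$ divides $t^lw$ for every non-zero $e\in\{0,\ldots,2^l\}^k$. For $l=0$, the divisibility is Lemma~\ref{identities} (ii). If in addition the sum vanishes and $e_i=1$, then $w$ is divisible by $x_{a_i}x_{-a_i}=0$.

For $l\geq1$, we may assume that $e=e'+e''$ with non-zero $e',e''\in\{0,\ldots,2^{l-1}\}^k$. Let $b'$ and $b''$ be the corresponding sums. By induction and \eqref{absorb}, the element $t^lw=x_{b'}t^{l-1}w$ is divisible by $x_{b'}x_{b''}$, and hence by $x_{b'+b''}$. Suppose that $b'+b''=0$. If $b'=0$, then $t^{l-1}w=0$ by induction. Otherwise $x_{b'}x_{b''}=0$.
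\end{proof}

\begin{lemma}
\label{cyclic}
Let $a$ have order $N$, where $1<N<2^m$. Then $t^{m-1}x_a=0$, unless $(m,N)$ is $(2,3)$ or $(3,7)$.
\end{lemma}
\begin{proof}
Lemma~\ref{zerosum} covers $N\leq2^{m-1}$, so let $N>2^{m-1}$ and $m\geq3$. For any $b$, the element $x_{2b}$ divides $x_b^2=tx_b$, and $x_{3b}$ divides $x_b^3=t^2x_b$. Thus \eqref{absorb} gives
$$
t^2x_b=tx_bx_{2b},\qquad t^3x_b=t^2x_bx_{3b}.
$$
If $m=3$ and $N\leq6$, then we apply Lemma~\ref{zerosum} with $l=1$ to $x_ax_{2a}$. If $m\geq4$, then
$$
t^{m-1}x_a=t\,x_a\,x_{3a}\,x_{6a}\cdots x_{3\cdot2^{m-3}a},
$$
and the indices on the right are non-zero. The combinations of $1,3,6,\ldots,3\cdot2^{m-3}$ with coefficients in $\{0,1,2\}$ cover all integers from $0$ to $3\cdot2^{m-1}-4$. This range includes $N$, so Lemma~\ref{zerosum} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing} (i)]
Let $|A|<2^n$, and exclude the two exceptions. We show that every product
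$$
Z=s_{c_1}\cdots s_{c_j}\,x_{a_1}\cdots x_{a_k},\qquad j+k=n,\quad a_1,\ldots,a_k\neq0,
$$
whose indices generate $A$ is zero. Since $s_0=x_0$, these products include the generators of $\cB_n(A)$.

Let $A''$ be generated by the $a_i$, and let $r$ be the least number of generators of $A/A''$. By Lemma~\ref{identities} (iii), $Z$ does not change if we alter the $c_i$ modulo $A''$, or transform them by $\GL(j,\Z)$. Using the Smith normal form, we may assume that
$$
Z=s_{c_1}\cdots s_{c_r}\,t^l\,x_{a_1}\cdots x_{a_k},\qquad l=j-r,
$$
where $A/A''$ is the direct sum of the non-zero cyclic groups generated by the classes of $c_1,\ldots,c_r$. In particular, $|A''|\leq2^{-r}|A|<2^{l+k}$.

Let $k=1$. Lemma~\ref{cyclic} gives $Z=0$, unless $l\in\{1,2\}$ and $|A''|=2^{l+1}-1$. In that case $r\geq1$, as the exceptions are excluded, and $|A/A''|<\frac43\cdot2^r$. This forces $A/A''\cong(\Z/2)^r$. Since $|A''|$ is odd, we may choose $c_1$ of order two. Then $ts_{c_1}=2x_{c_1}x_{-c_1}=0$, and again $Z=0$. The case $k=0$ reduces to $k=1$ by expanding a factor $s_c$ with $c\neq0$.

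For $k\geq2$, we use induction on $k$. We have $(2^l+1)^k\geq2^{l+k}>|A''|$. By the pigeonhole principle, $\sum e_ia_i=0$ for some non-zero $e\in\Z^k$ with $|e_i|\leq2^l$. We substitute $x_{a_i}=s_{a_i}-x_{-a_i}$ whenever $e_i<0$, and expand. One term vanishes by Lemma~\ref{zerosum}, and the others vanish by induction.

The exceptions are genuine, since $\cB_2(\Z/3)\cong\Z$ directly from \eqref{relB}, and $\cB_3(\Z/7)\neq0$ by Theorem~\ref{order}.

Finally, let $|A|=2^n$. Choose a chain $0=A_0\subsetneq\cdots\subsetneq A_n=A$, and let $\ell(a)$ be the least $i$ with $a\in A_i$. We define $F(a_1,\ldots,a_n)\in\Z/2$ to be $1$ exactly when $\{\ell(a_1),\ldots,\ell(a_n)\}=\{1,\ldots,n\}$. If $a=b$, then $F$ vanishes on both sides of \eqref{relB}. If $\ell(a)<\ell(b)$, then $F(a,b-a,\ldots)=F(a,b,\ldots)$ and $F(a-b,b,\ldots)=0$. If $\ell(a)=\ell(b)$ and $a\neq b$, then $F(a,b,\ldots)=0$, and the other two terms are equal. Thus $F$ is a non-zero homomorphism on $\cB_n(A)$.
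\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing} (ii)]
By Theorem~\ref{comparison} and Proposition~\ref{splitting}, it suffices to prove that $\cM_k^-(A)_\Q=0$ whenever $|A|<3^k$. In $M^-_\Q$, we have $x_u=0$ if $2u=0$. Moreover, \eqref{relM} for the pair $(u,2u)$ gives $2x_ux_{2u}=x_u^2=2x_0x_u=0$ for every $u$.

Given $a_1,\ldots,a_k$, the pigeonhole principle yields a non-trivial relation $\sum e_ia_i=0$ with $|e_i|\leq2$. After changing signs, we may assume that $e_i\geq0$. Let $u$ be the sum of the $a_i$ with $e_i=2$, so that those with $e_i=1$ sum to $-2u$. If both values occur, then $x_{a_1}\cdots x_{a_k}$ is divisible by $x_ux_{-2u}=0$, by Lemma~\ref{identities} (ii). If only one of them occurs, then it is divisible by some $x_v$ with $2v=0$, and vanishes as well.
\end{proof}

\end{document}
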